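\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\ep{\varepsilon}
\def\SH{{\mathrm{SH}}}
\def\FHW{{\mathrm{FHW}}}
\def\HF{{\mathrm{HF}}}
\def\len{{\mathrm{len}}}
\def\pr{{\mathrm{pr}}}
\def\vol{{\mathrm{vol}}}
\def\area{{\mathrm{area}}}
\def\supp{{\mathrm{supp}\,}}
\def\interior{{\mathrm{int}\,}}

\begin{document}
\pagestyle{plain}

\title[Symplectic isoperimetric inequalities]
{Homology of loop spaces and the constants in symplectic isoperimetric inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to universal factors, the best constants in Viterbo's isoperimetric inequalities for billiards and for Lagrangian submanifolds.
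Using Irie's loop space formula for the symplectic homology capacity, we show that every smooth bounded domain $V\subset\R^n$, convex or not, carries a periodic billiard trajectory of length at most $56\sqrt n\,|V|^{1/n}$.
We also show that
(i) a closed Lagrangian $L\subset\C^n$ has displacement energy at most $2n\,\vol(L)^{2/n}$,
(ii) Hamiltonian deformations of the Clifford torus cannot decrease $\vol^{1/n}$ by more than the factor $\sqrt{8\pi}$, which is Oh's conjecture up to a universal constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Three isoperimetric problems}

Fix an integer $n\ge2$.
We identify $T^*\R^n$ with $\C^n$ by $z_i=p_i+\sqrt{-1}\,q_i$, and write $\omega=\sum_i dp_i\wedge dq_i$ and $\pr(q,p)=q$.
The Lebesgue measure of $V\subset\R^n$ is denoted by $|V|$, and the Riemannian volume of a submanifold $L\subset\C^n$ by $\vol(L)$.
The \emph{displacement energy} $e(X)$ of a compact set $X$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over compactly supported Hamiltonians whose time-one map sends $X$ off itself.

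Viterbo \cite{V00} proved that there are finite constants $B_n$ and $E_n$ with the following properties.
\begin{itemize}
\item Every bounded domain $V\subset\R^n$ with smooth boundary carries a periodic billiard trajectory of length at most $B_n|V|^{1/n}$.
\item Every closed embedded Lagrangian submanifold $L\subset\C^n$ satisfies $e(L)\le E_n\vol(L)^{2/n}$.
\end{itemize}
Let $B_n$ and $E_n$ stand for the best such constants.
Our first two problems are to find their orders of growth in $n$.

\begin{rem}
For \emph{convex} domains, Artstein-Avidan--Ostrover \cite{AO} obtained a billiard constant $O(\sqrt n)$, which is the right order.
For general domains, Irie \cite{I14} bounded the length by $2(n+1)$ times the inradius, which yields $B_n=O(n^{3/2})$.
We know of no earlier estimate of $B_n$ that is better than linear in $n$.
The bound for $E_n$ in \cite{V00} is exponential in $n$.
\end{rem}

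The third problem concerns the Clifford torus
\[
T_a:=\{z\in\C^n\mid \pi|z_1|^2=\cdots=\pi|z_n|^2=a\},\qquad \vol(T_a)=(4\pi a)^{n/2}.
\]

\begin{conj}[\cite{Oh}]\label{conj_Oh}
Every Hamiltonian diffeomorphism $\varphi$ of $\C^n$ satisfies $\vol(\varphi(T_a))\ge\vol(T_a)$.
\end{conj}

Oh allowed circles of different radii, and in that generality the statement is false for $n\ge3$; see \cite{V00,IO}.
To our knowledge Conjecture \ref{conj_Oh} is open, and the best available substitute is $\vol(\varphi(T_a))\ge(a/E_n)^{n/2}$, which follows from $e(T_a)=a$.
We will see that $E_n$ grows linearly.
Thus this substitute misses the conjecture by a factor of order $n^{n/2}$, even with the best constant.
For the analogous problem in $\C P^n$, estimates are available from integral geometry \cite{Gol}.

\subsection{Main results}

Our starting point is the work of Irie \cite{I22}.
He expressed the symplectic homology capacity $c_{\SH}$ of a fiberwise convex set as a min-max value of a length functional on loops in $\R^n$.
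He then estimated this value for a set cut by a hyperplane, by concatenating two loops, one for each side.
We cut along periodic families of hyperplanes at many scales, and concatenate loops along a binary tree.
This gives the following theorem, whose terminology is recalled in Section 2.

\begin{thm}\label{thm_capacity}
Let $K\subset T^*\R^n$ be a fiberwise convex RCT set, and suppose that $\sum_i|p_i|\le R$ for every $(q,p)\in K$.
Then
\[
c_{\SH}(K)\le 56\,R\,|\pr(K)|^{1/n}.
\]
\end{thm}

The constant does not depend on $n$, and nothing is assumed about the shape of $\pr(K)$.
The first application answers the billiard problem.

\begin{cor}\label{cor_billiard}
Every bounded domain $V\subset\R^n$ with smooth boundary carries a periodic billiard trajectory with at most $n+1$ bounces and length at most $56\sqrt n\,|V|^{1/n}$.
Moreover,
\[
0.96\sqrt n\le B_n\le56\sqrt n.
\]
\end{cor}

For the second application, recall that Artstein-Avidan--Milman--Ostrover \cite{AMO} proved Viterbo's volume-capacity inequality for convex bodies up to a universal constant.
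We obtain the same conclusion for Lagrangian products in which one factor is arbitrary.
A convex body is \emph{unconditional} if it is invariant under all changes of signs of the coordinates.

\begin{cor}\label{cor_product}
Let $V\subset\R^n$ be compact and let $T\subset\R^n$ be an unconditional convex body.
Every fiberwise convex RCT set $K\subset V\times T$ satisfies
\[
c_{\SH}(K)\le28\,n\,(|V||T|)^{1/n}\le77\,\big(n!\,|V||T|\big)^{1/n}.
\]
\end{cor}

The proof of Theorem \ref{thm_capacity} has two steps.
We construct a periodic barrier whose complement has small capacity, and we observe that a set of small measure misses some translate of it.
The same plan works for the Lagrangian problems, with a barrier that is a product of planar grids.
Its complement is not fiberwise convex, so Irie's formula is replaced there by estimates in the plane, which we add up over the $n$ factors.

\begin{thm}\label{thm_energy}
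Every compact $n$-dimensional submanifold $L\subset\C^n$ satisfies $e(L)\le2n\,\vol(L)^{2/n}$.
Moreover,
\[
n/69\le E_n\le2n.
\]
\end{thm}

For monotone tori the factor $n$ can be removed.
A Lagrangian torus $L\subset\C^n$ is \emph{monotone with constant $a>0$} if $\area(w)=\frac a2\mu(w)$ for all $w\in H_1(L;\Z)$.
Here $\area(w)$ is the symplectic area of a spanning disk and $\mu$ is the Maslov class.
Examples are $T_a$ and its Hamiltonian images.

\begin{thm}\label{thm_tori}
If $L\subset\C^n$ is a monotone Lagrangian torus with constant $a$, then $\vol(L)\ge(a/2)^{n/2}$.
In particular, for every Hamiltonian diffeomorphism $\varphi$,
\[
\vol(\varphi(T_a))^{1/n}\ \ge\ \frac1{\sqrt{8\pi}}\,\vol(T_a)^{1/n}.
\]
\end{thm}

Thus all three problems are solved up to universal factors.
We do not find the exact values of $B_n$ and $E_n$, and we do not prove Conjecture \ref{conj_Oh}, which asks for $1$ in place of $1/\sqrt{8\pi}$.

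\begin{rem}
Several ingredients come from earlier work.
\begin{itemize}
\item Translating a lattice at random goes back to Federer--Fleming \cite{FF}.
Bounding displacement energy by the measures of Lagrangian projections is the strategy of \cite{V00}.
Loops made of segments that run out of the domain and back appear in \cite{I14}.
\item Lagrangian barriers were discovered by Biran \cite{Bir}.
In dimension four, Opshtein--Schlenk \cite{OS} proved that complements of products of planar grids embed into small cylinders.
\item The comparison of action and index near a Lagrangian torus is due to Viterbo \cite{V90}.
Areas of disks on Lagrangians are related to the growth of higher capacities in \cite{CM,Per,FL}.
The bound in Lemma \ref{lem_upper} is modelled on the capacities of a union of cylinders, computed in \cite{GH}.
For bounds on equivariant capacities by means of the Gysin sequence, see \cite{GS}.
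\end{itemize}
\end{rem}

\subsection{Structure of this paper}

Section 2 recalls the loop space formula and turns it into a criterion for upper bounds.
Theorem \ref{thm_capacity} is proved in Section 3, where the main construction is Proposition \ref{prop_loops}.
Its two corollaries are derived in Section 4.
Section 5 contains the proof of Theorem \ref{thm_energy}, and Section 6 that of Theorem \ref{thm_tori}.
The last two sections do not depend on Sections 2--4.

\section{The capacity $c_{\SH}$ and loop space homology}

\subsection{The loop space formula}

A set $K\subset T^*\R^n$ is \emph{fiberwise convex} if each $K_q:=K\cap T_q^*\R^n$ is convex.
A \emph{$C^\infty$-RCT set} is a compact connected domain with smooth boundary for which there is a vector field $X$ on $T^*\R^n$, with $L_X\omega=\omega$, pointing strictly outwards along the boundary.
An \emph{RCT set} is the intersection of a decreasing sequence of such domains.
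(RCT stands for restricted contact type.)
We refer to \cite[Section 2]{I22} for the definition of $c_{\SH}$ on RCT sets; only the two theorems below will be used.

Let $\Lambda$ be the space of $L^{1,2}$-loops $S^1=\R/\Z\to\R^n$.
For a compact fiberwise convex set $K$ and $\gamma\in\Lambda$, put
\[
\len_K(\gamma):=\int_{S^1}\max_{p\in K_{\gamma(t)}}p\cdot\dot\gamma(t)\,dt
\]
if $\gamma(S^1)\subset\pr(K)$, and $\len_K(\gamma):=-\infty$ otherwise.
Let $\Lambda^b_K:=\{\len_K<b\}$.
For $b>0$, constant loops define a map of pairs
\[
j^b_K:(\R^n,\R^n\setminus\pr(K))\to(\Lambda^b_K,\Lambda^0_K).
\]
Let $\nu\in H_n(\R^n,\R^n\setminus\pr(K);\Z/2)$ be the orientation class.

\begin{thm}[{\cite[Corollary 3.8]{I22}}]\label{thm_Irie}
If $K$ is a fiberwise convex RCT set, then
$c_{\SH}(K)=\inf\{b>0\mid (j^b_K)_*\nu=0\}$.
\end{thm}

Billiards enter through the Floer--Hofer--Wysocki capacity $c_{\FHW}$, which is defined for open sets and is monotone under inclusions.

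\begin{thm}\label{thm_known}
\begin{enumerate}
\item[(i):] {\rm(\cite[Proposition 5.7]{Her}; see \cite[Remark 1.2]{I22})}
Every $C^\infty$-RCT set $K$ satisfies $c_{\SH}(K)=c_{\FHW}(\interior K)$.
\item[(ii):] {\rm(\cite{I14})}
A bounded domain $V\subset\R^n$ with smooth boundary carries a periodic billiard trajectory with at most $n+1$ bounces and length $c_{\FHW}(V\times\{|p|<1\})$.
\end{enumerate}
\end{thm}

\subsection{Upper bounds from families of loops}

We write $|v|_\infty:=\max_i|v_i|$ and $\len_\infty(\gamma):=\int_{S^1}|\dot\gamma(t)|_\infty\,dt$.

\begin{lem}\label{lem_criterion}
Let $K$ and $R$ be as in Theorem \ref{thm_capacity}.
Suppose that $\R^n\to\Lambda$, $x\mapsto\gamma_x$, is a continuous map such that, for every $x$,
\[
\gamma_x(0)=x,\qquad\len_\infty(\gamma_x)\le D,\qquad\gamma_x(S^1)\not\subset\pr(K).
\]
Then $c_{\SH}(K)\le RD$.
\end{lem}

\begin{proof}
Take $b>RD$, and put $\gamma_{x,\theta}:=x+\theta(\gamma_x-x)$ for $\theta\in[0,1]$.
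Since $p\cdot v\le R|v|_\infty$ for $(q,p)\in K$, we have $\len_K(\gamma_{x,\theta})\le RD<b$.
The loop $\gamma_{x,\theta}$ passes through $x$, so it lies in $\Lambda^0_K$ whenever $x\notin\pr(K)$.
Hence $j^b_K$ is homotopic, as a map of pairs, to $x\mapsto\gamma_x$.
The latter map takes all its values in $\Lambda^0_K$.
Thus $(j^b_K)_*=0$, and Theorem \ref{thm_Irie} applies.
\end{proof}

\section{Proof of Theorem \ref{thm_capacity}}

In view of Lemma \ref{lem_criterion}, we look for a sparse set which can be reached from every point by a short loop, continuously in the point.

For $t\in\R$, let $h(t)$ be the least integer $j\ge0$ with $t\in4^{-j}\Z$, and let $h(t):=\infty$ if there is none.
The barrier is
\[
P:=\Big\{y\in\R^n\ \Big|\ \sum_{i=1}^nh(y_i)\le n\Big\}.
\]
It is invariant under $\Z^n$.

\begin{lem}\label{lem_count}
The set $P/\Z^n$ has at most $14^n$ points.
\end{lem}

\begin{proof}
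In $[0,1)$ there is one point with $h=0$, and there are $3\cdot4^{j-1}$ points with $h=j$ for each $j\ge1$.
Therefore
\[
\sum_{t\in[0,1),\ h(t)<\infty}8^{-h(t)}=1+\frac34\sum_{j\ge1}2^{-j}=\frac74.
\]
Each $y\in P$ satisfies $1\le8^n\prod_i8^{-h(y_i)}$.
Summing over $y\in P\cap[0,1)^n$ gives the bound $8^n(7/4)^n=14^n$.
\end{proof}

\begin{prop}\label{prop_loops}
There is a continuous map $\R^n\to\Lambda$, $x\mapsto\gamma_x$, such that for every $x$:
\begin{enumerate}
\item[(i):] $\gamma_x(0)=x$,
\item[(ii):] $\len_\infty(\gamma_x)\le4$,
\item[(iii):] $\gamma_x$ passes through a point of $P$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.}
Put $d_j:=4^{1-j}$ for $j\ge1$.
For $\sigma\in\{0,1\}$, define $f_{j,\sigma}:\R\to\R$ on each interval $|t-md_j|\le d_j/2$, $m\in\Z$, by
\[
f_{j,\sigma}(t):=\begin{cases}md_j&(m\equiv\sigma\bmod2),\\ md_j+2(t-md_j)&(m\not\equiv\sigma\bmod2).\end{cases}
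\]
The formulas agree at common endpoints, so $f_{j,\sigma}$ is continuous.
The following properties are immediate.
\begin{itemize}
\item[(a):] $|f_{j,\sigma}(t)-t|\le d_j/2$ for every $t$.
\item[(b):] $f_{j,\sigma}$ fixes every point of $d_j\Z$, hence every point of $d_l\Z$ for $l\le j$.
\item[(c):] For every $t$, at least one of $f_{j,0}(t)$ and $f_{j,1}(t)$ lies in $d_j\Z$.
\end{itemize}
We let $f_{j,\sigma}$ act on $\R^n$ coordinate by coordinate.

\textbf{Step 2.}
Choose $J$ with $2^J>n$.
Consider the rooted binary tree whose vertices are the words $w=(\sigma_1,\ldots,\sigma_j)$ with $0\le j\le J$.
For $x\in\R^n$, send the root to $x$, send $w$ to
\[
x_w:=f_{j,\sigma_j}\circ\cdots\circ f_{1,\sigma_1}(x),
\]
and extend affinely over the edges.
Fix once and for all a closed walk which starts at the root and traverses every edge twice.
Parametrize it by $S^1$, giving the same time to each step, and let $\gamma_x$ be its image.
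This is a polygon with fixed break times whose vertices depend continuously on $x$.
So $x\mapsto\gamma_x$ is continuous in $L^{1,2}$, and (i) holds.

There are $2^j$ edges between depths $j-1$ and $j$.
By (a), each of them has $|\cdot|_\infty$-length at most $d_j/2$.
Hence
\[
\len_\infty(\gamma_x)\le\sum_{j=1}^J2^jd_j=\sum_{j=1}^J4\cdot2^{-j}\le4,
\]
which is (ii).

\textbf{Step 3.}
Fix $x$.
We choose $\sigma_1,\ldots,\sigma_J$ in turn, so that at most $2^{-j}n$ coordinates of $x_{(\sigma_1,\ldots,\sigma_j)}$ lie outside $d_j\Z$.
For $j=1$ this is possible by (c) and the pigeonhole principle.
Suppose that $\sigma_1,\ldots,\sigma_{j-1}$ have been chosen.
By (b), the coordinates lying in $d_{j-1}\Z\subset d_j\Z$ are fixed by both $f_{j,0}$ and $f_{j,1}$.
There are at most $2^{1-j}n$ other coordinates.
By (c), one of the two maps sends at least half of those into $d_j\Z$, and this determines $\sigma_j$.

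Let $y:=x_{(\sigma_1,\ldots,\sigma_J)}$.
By (b), a coordinate which lies in $d_j\Z$ at depth $j$ does not move afterwards.
Since $h(t)\ge j$ means exactly $t\notin d_j\Z$, we obtain
\[
\#\{i\mid h(y_i)\ge j\}\le2^{-j}n\qquad(1\le j\le J).
\]
For $j=J$ the right side is less than $1$, so $h(y_i)<J$ for all $i$.
Consequently
\[
\sum_ih(y_i)=\sum_{j=1}^J\#\{i\mid h(y_i)\ge j\}\le n.
\]
Thus $y\in P$, and $\gamma_x$ passes through $y$.
\end{proof}

We can now prove Theorem \ref{thm_capacity}.
Put $V:=\pr(K)$ and take any $s>14|V|^{1/n}$.
The set of $v\in\R^n/s\Z^n$ for which $sP+v$ meets $V$ is a union of at most $14^n$ translates of the image of $V$, by Lemma \ref{lem_count}.
Its measure is at most $14^n|V|<s^n$.
So there is $v\in\R^n$ with $(sP+v)\cap V=\emptyset$.
The loops $v+s\gamma_{(x-v)/s}$ then satisfy the assumptions of Lemma \ref{lem_criterion} with $D=4s$.
Hence $c_{\SH}(K)\le4Rs$, and we let $s$ decrease to $14|V|^{1/n}$.
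\qed

\section{Proofs of Corollaries \ref{cor_billiard} and \ref{cor_product}}

\subsection{Proof of Corollary \ref{cor_billiard}}

We first enclose the disk cotangent bundle of $V$ in a $C^\infty$-RCT set.
Choose a proper smooth function $\rho$ on $\R^n$, bounded below and with $0$ as a regular value, such that $V=\{\rho<0\}$.
Let $\delta\in(0,1)$ be so small that $[0,\delta]$ consists of regular values.
Take a smooth function $g$ on $\R$ with $g=0$ on $(-\infty,0]$, $g'>0$ on $(0,\infty)$, and $g(\delta)=2$.
Define
\[
K_\delta:=\{F\le1+\delta\},\qquad F(q,p):=|p|^2+g(\rho(q)).
\]
This set is compact, connected and fiberwise convex.
Its interior contains $V\times\{|p|<1\}$, and $\pr(K_\delta)\subset\{\rho<\delta\}$.

Let $Y$ be a compactly supported vector field on $\R^n$ equal to $\nabla\rho$ on $\{\rho\le1\}$.
For $\ep>0$ put
\[
X:=p\cdot\partial_p+\ep\big(Y\cdot\partial_q-(DY^{T}p)\cdot\partial_p\big).
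\]
The second term is a Hamiltonian vector field, so $L_X\omega=\omega$.
If $\ep$ is small, then on $K_\delta$
\[
dF(X)\ge|p|^2+\ep\,g'(\rho)|\nabla\rho|^2.
\]
At a point of $\{F=1+\delta\}$, either $p\ne0$ or $0<\rho<\delta$, so the right side is positive.
Hence $K_\delta$ is a $C^\infty$-RCT set.

On $K_\delta$ we have $\sum_i|p_i|\le\sqrt{n(1+\delta)}$.
Theorem \ref{thm_known} (i) and Theorem \ref{thm_capacity} give
\[
c_{\FHW}(V\times\{|p|<1\})\le c_{\SH}(K_\delta)\le56\sqrt{n(1+\delta)}\;|\{\rho<\delta\}|^{1/n}.
\]
Letting $\delta\to0$ and applying Theorem \ref{thm_known} (ii), we obtain the required trajectory.

For the lower bound, let $\kappa_n$ be the volume of the unit ball in $\R^n$.
Integrating $\exp(-\pi|x|^2)$ over the ball of radius $\sqrt{n/2\pi}$ shows that
\begin{equation}\label{eq_ball}
\kappa_n\le(2\pi\mathrm e/n)^{n/2},\qquad\mathrm e=\exp(1).
\end{equation}
Periodic billiard trajectories in the unit ball have length at least $4$.
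Thus $B_n\ge4\sqrt{n/(2\pi\mathrm e)}>0.96\sqrt n$.
\qed

\subsection{Proof of Corollary \ref{cor_product}}

Let $t\in T\cap\R^n_{>0}$ maximize the product of the coordinates.
Differentiating this product along segments in $T$ which start at $t$, and using the symmetries of $T$, we get $\sum_i|p_i|/t_i\le n$ on $T$.
Also $T\supset\prod_i[-t_i,t_i]$.

If $A$ is a positive diagonal matrix of determinant one, the symplectic map $(q,p)\mapsto(Aq,A^{-1}p)$ preserves the assumptions, the two volumes, and the min-max value in Theorem \ref{thm_Irie}.
So we may assume $t_1=\cdots=t_n=:\tau$.
Then $2\tau\le|T|^{1/n}$, and Theorem \ref{thm_capacity} with $R=n\tau$ gives the first inequality.
The second follows from $n\le\mathrm e\,(n!)^{1/n}$.
\qed

\section{Proof of Theorem \ref{thm_energy}}

The barrier in this section and the next is $\Gamma^n\subset\C^n$, where
\[
\Gamma:=\{p+\sqrt{-1}\,q\mid p\in\Z\text{ or }q\in\Z\}\subset\C.
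\]

\subsection{Avoiding the barrier}

\begin{lem}\label{lem_avoid}
If $L\subset\C^n$ is a compact $n$-dimensional submanifold with $\vol(L)<2^{-n/2}$, then some translate of $L$ is disjoint from $\Gamma^n$.
\end{lem}

\begin{proof}
For $I\subset\{1,\ldots,n\}$, let $\pi_I:\C^n\to\R^n$ be the projection which keeps $q_i$ for $i\in I$ and $p_i$ for $i\notin I$.
Then $\Gamma^n=\bigcup_I\pi_I^{-1}(\Z^n)$.
The set of $v\in[0,1]^{2n}$ for which $L+v$ meets $\pi_I^{-1}(\Z^n)$ has measure at most $|\pi_I(L)|$.

Let $J_I$ be the absolute value of the Jacobian of $\pi_I|_L$.
The Cauchy--Binet formula gives $\sum_IJ_I^2\le1$, so $\sum_IJ_I\le2^{n/2}$.
Hence
\[
\sum_I|\pi_I(L)|\le\int_L\sum_IJ_I\le2^{n/2}\vol(L)<1.\qedhere
\]
\end{proof}

\begin{lem}\label{lem_plane}
Let $X\subset\C^n$ be compact and disjoint from $\Gamma^n$.
There are compact sets $\Delta\subset S\subset\C$ and a compactly supported smooth function $g:\C\to[0,1)$ such that:
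\begin{enumerate}
\item[(i):] $X\subset S^n$, and every $z\in X$ has a coordinate $z_i\in\interior\Delta$;
\item[(ii):] the time-one map $\psi$ of $g$ satisfies $\psi(\Delta)\cap S=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, there is $\delta>0$ such that every $z\in X$ has a coordinate at distance at least $\delta$ from $\Gamma$.
Only finitely many cells of $\Gamma$ meet the $n$ planar projections of $X$.
In the interior of each such cell choose a smooth closed disk $D_j$ whose interior contains all points of the cell at distance at least $\delta$ from $\Gamma$.
Each $D_j$ has area less than $1$.
Let $\Delta:=\bigcup_jD_j$, and let $S$ be a round disk containing all these closed cells.
Then (i) holds.

Choose pairwise disjoint closed disks $D_j'$ outside $S$, with $D_j'$ of the same area as $D_j$.
Join $D_j$ to $D_j'$ by pairwise disjoint arcs whose interiors avoid all the disks.
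Thickening these unions slightly, we get pairwise disjoint open topological disks $O_j\supset D_j\cup D_j'$ of areas $2A_j<2$.
By Moser's theorem, $O_j$ is symplectomorphic to the rectangle $\{0<q<2A_j,\ 0<p<1\}$ in such a way that $D_j$ and $D_j'$ become a disk in $\{q<A_j\}$ and its translate by $A_j$ in the $q$-direction.
This translation is the time-one map of the function $A_jp$.
Cut the function off outside the region swept out by the disk.
The result is a function $g_j:O_j\to[0,A_j]$ with compact support whose time-one map sends $D_j$ to $D_j'$.
The supports are disjoint, so $g:=\sum_jg_j$ has the required properties.
\end{proof}

\subsection{The two bounds}

Let $X$, $g$ and $\psi$ be as in Lemma \ref{lem_plane}.
The function $\sum_ig(z_i)$ takes values in $[0,n)$, and its time-one map is $\psi\times\cdots\times\psi$.
This map sends every point of $X$ out of $S^n$, so it displaces $X$.
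After cutting off the Hamiltonian away from the trajectories starting in $X$, we get $e(X)\le n$.

Now let $L$ be a compact $n$-dimensional submanifold, and take $s$ with $s^n>2^{n/2}\vol(L)$.
By Lemma \ref{lem_avoid}, a translate of $s^{-1}L$ misses $\Gamma^n$.
Hence $e(L)\le ns^2$.
Letting $s$ decrease, we obtain $e(L)\le2n\,\vol(L)^{2/n}$.

For the lower bound on $E_n$, consider the closed embedded Lagrangian
\[
L_0:=\{\exp(\sqrt{-1}\,\theta)\,x\mid\theta\in\R,\ x\in\R^n,\ |x|=1\}.
\]
The standard radial primitive of $\omega$ restricts to $d\theta/2$ on $L_0$, and $\theta$ is defined modulo $\pi$.
So all disks with boundary on $L_0$ have area in $\frac\pi2\Z$.
Chekanov \cite{Che} proved that the displacement energy of a closed Lagrangian in $\C^n$ is at least the infimum of the positive areas of such disks.
Thus $e(L_0)\ge\pi/2$.

On the other hand $\vol(L_0)=\pi n\kappa_n$.
Using (\ref{eq_ball}) and $(\pi n)^{2/n}\le2\pi$, we get $\vol(L_0)^{2/n}\le4\pi^2\mathrm e/n$.
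Therefore $E_n\ge n/(8\pi\mathrm e)\ge n/69$.
\qed

\section{Proof of Theorem \ref{thm_tori}}

By Lemma \ref{lem_avoid} and the rescaling used in Section 5.2, Theorem \ref{thm_tori} is reduced to the following statement.

\begin{prop}\label{prop_tori}
If a monotone Lagrangian torus $L\subset\C^n$ with constant $a$ is disjoint from $\Gamma^n$, then $a\le1$.
\end{prop}

The estimate $e(L)\le n$ only gives $a\le n$.
We will use a sequence of equivariant spectral invariants $c_k$.
The barrier bounds them above by $n+k$, while the torus makes them grow like $ak$.
The term $n$ disappears as $k\to\infty$.

\subsection{Equivariant spectral invariants}

Let $W:=(\C/\ell\Z^2)^n$, where $\ell>0$.
For $H\in C^\infty(W)$ and a contractible loop $x$, put
\[
\A_H(x):=\int_{S^1}H(x(t))\,dt+\area(x).
\]
The critical points, which we call \emph{orbits}, are the contractible one-periodic solutions of $\dot q=-\partial_pH$, $\dot p=\partial_qH$.
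Their mean index $\hat\mu$ is normalized so that one counterclockwise turn of $\C$ has mean index $2$.
Let $\HF^{<\lambda}_*(H)$ and $\HF^{S^1,<\lambda}_*(H)$ be the filtered Floer homology of $\A_H$ and its $S^1$-equivariant version, over $\Q$.
We grade them so that critical points of a $C^2$-small Morse function have their Morse index as degree.
We use the following standard facts; see \cite{V99,BO} and \cite[Section 2]{GG}.

\begin{enumerate}
\item[(F1):] There is an exact Gysin sequence, natural in $\lambda$,
\[
\HF^{<\lambda}_j(H)\to\HF^{S^1,<\lambda}_j(H)\xrightarrow{\,D\,}\HF^{S^1,<\lambda}_{j-2}(H)\to\HF^{<\lambda}_{j-1}(H).
\]
\item[(F2):] For large $\lambda$, the two groups are $H_*(W)$ and $H_*(W)\otimes H_*(\C P^\infty)$.
The classes $u_k:=[W]\otimes[\C P^k]$ satisfy $Du_k=u_{k-1}$.
If $H$ is $C^2$-small, the groups at level $\lambda$ are obtained by replacing $W$ with $\{H<\lambda\}$.
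\item[(F3):] If $H\le G$, there are continuation maps from the groups of $G$ to those of $H$ at each level, compatible with (F2).
\item[(F4):] Suppose that $[\lambda,\lambda']$ contains no critical value of $H$, and that the equivariant Floer homology in this action window is nonzero in degree $j$.
Then there is a nonconstant orbit $x$ with $\A_H(x)\in[\lambda,\lambda']$ and $|\hat\mu(x)-j|\le3n$.
\end{enumerate}
Rational coefficients are needed for (F4).
The value $3n$ is not sharp, and any constant depending only on $n$ would do.

Let $c(H)$ be the infimum of $\lambda$ such that $[W]$ comes from $\HF^{<\lambda}_*(H)$.
Let $c_k(H)$ be the infimum of $\lambda$ such that $u_k$ comes from $\HF^{S^1,<\lambda}_*(H)$.
Then $c_0(H)\le c(H)$, and by (F3) all these numbers are nondecreasing in $H$.

The \emph{boundary depth} $\beta(H)$ is the supremum of the lengths of the finite bars in the barcode of $\HF^{<\lambda}_*(H)$.
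Thus a class at level $\lambda$ which maps to zero in $H_*(W)$ vanishes at every level greater than $\lambda+\beta(H)$.
Both $c$ and $\beta$ are continuous in the $C^0$-norm of $H$.
We need two more known facts, which hold on tori of every even dimension.
\begin{enumerate}
\item[(F5):] $c(H)\le e(\supp H)$, where $e$ is taken in the torus \cite{FGS}.
\item[(F6):] $\beta(H)\le c(H)+c(-H)$ \cite{KS}.
\end{enumerate}

\begin{lem}\label{lem_Gysin}
For every $G\in C^\infty(W)$ and $k\ge0$, we have $c_k(G)\le c(G)+k\beta(G)$.
\end{lem}

\begin{proof}
It suffices to show $c_k(G)\le c_{k-1}(G)+\beta(G)$ for $k\ge1$.
Take $\lambda>c_{k-1}(G)$ and $y\in\HF^{S^1,<\lambda}_{2n+2k-2}(G)$ mapping to $u_{k-1}$.
The connecting map in (F1) sends $y$ to a class in $\HF^{<\lambda}_{2n+2k-1}(G)$.
Since $H_{2n+2k-1}(W)=0$, this class vanishes at any level $\lambda'>\lambda+\beta(G)$.
So at level $\lambda'$ the image of $y$ equals $Dy'$ for some $y'$.
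At large levels $D$ is injective in degree $2n+2k$, because $H_{2n+2k}(W)=0$.
Hence $y'$ maps to $u_k$.
\end{proof}

\subsection{The upper bound}

Apply Lemma \ref{lem_plane} to $X=L$.
Take $\ell$ so large that $S$ and $\supp g$ lie in the interior of a fundamental square.
From now on we regard $\Delta$ and $S$ as subsets of $\C/\ell\Z^2$, and $L$ as a subset of $W$.
Put
\[
U:=\{z\in W\mid z_i\in\interior\Delta\text{ for some }i\}.
\]
This is an open neighborhood of $L$.

\begin{lem}\label{lem_upper}
If $H\in C^\infty(W)$ is supported in $U$, then $c_k(H)\le n+k$ for every $k\ge0$.
\end{lem}

\begin{proof}
There is a compact set $\Delta'\subset\interior\Delta$ such that every point of $\supp H$ has a coordinate in $\Delta'$.
Choose a smooth function $f\ge0$ on $\C/\ell\Z^2$, supported in $\Delta$, with $f\ge\max H$ on $\Delta'$.
Then
\[
H\le G:=f(z_1)+\cdots+f(z_n).
\]
Lemma \ref{lem_plane} (ii) gives $e(\Delta)\le1$, so $c(f)\le1$ by (F5).
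Since $c(-f)\le c(0)=0$, (F6) gives $\beta(f)\le1$.

After a small nondegenerate perturbation of $f$, the filtered Floer complex of $G$ is the $n$-th tensor power of that of $f$.
Hence $c(G)\le nc(f)\le n$.
A filtered complex over a field is a direct sum of elementary complexes, one for each bar.
The tensor product of a finite bar with any bar consists of finite bars of no greater length, and the product of two infinite bars is infinite.
Hence $\beta(G)\le\beta(f)\le1$.
Lemma \ref{lem_Gysin} now yields $c_k(H)\le c_k(G)\le n+k$.
\end{proof}

\subsection{The lower bound}

Choose a Weinstein neighborhood of $L$ inside $U\cap S^n$, with coordinates $(\theta,\eta)\in\R^n/\Z^n\times\{|\eta|<2\ep\}$, in which $L=\{\eta=0\}$ and $\omega=\sum_id\eta_i\wedge d\theta_i$.
Given $m>0$, let $\chi:[0,\infty)\to[0,m]$ be a smooth function equal to $m$ near $0$ and to $0$ on $[\ep,\infty)$, with $\chi'<0$ wherever $0<\chi<m$.
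Put $H_m:=\chi(|\eta|)$, extended by zero.
The only critical values of $H_m$ are $0$ and $m$.

\begin{lem}\label{lem_lower}
For every $k\ge0$, we have $c_k(H_m)\ge\min\{m,\ a(k-n/2)\}$.
\end{lem}

\begin{proof}
Along a nonconstant orbit $x$, the vector $\eta$ is constant and $\dot\theta$ equals
\[
w:=-\chi'(|\eta|)\,\eta/|\eta|\in\Z^n=H_1(L;\Z).
\]
Since $\chi\ge0$ and $\chi'\le0$,
\[
\A_{H_m}(x)=\chi(|\eta|)+\eta\cdot w+\area(w)\ge\area(w)=\tfrac a2\mu(w).
\]
In the frame $(\partial_\theta,\partial_\eta)$, the linearized flow along $x$ is a path of shears, whose mean index is zero.
Passing to the constant frame of $\C^n$ adds the Maslov index, so $\hat\mu(x)=\mu(w)$.
Thus every nonconstant orbit satisfies
\begin{equation}\label{eq_action_index}
\A_{H_m}(x)\ge\tfrac a2\,\hat\mu(x).
\end{equation}

For small $\delta>0$, (F2) and (F3) give $c_k(H_m)\ge c_k(\delta H_m)=\delta m>0$.
So we may assume $0<c_k(H_m)<m$.
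Choose $\lambda,\lambda'$ outside the action spectrum, which is nowhere dense, with
\[
0<\lambda<c_k(H_m)<\lambda'<m.
\]
The class $u_k$ comes from level $\lambda'$ but not from level $\lambda$.
By the long exact sequence, the equivariant homology in the window $[\lambda,\lambda']$ is nonzero in degree $2n+2k$.
By (F4), there is a nonconstant orbit $x$ with $\A_{H_m}(x)\le\lambda'$ and $\hat\mu(x)\ge2k-n$.
Then (\ref{eq_action_index}) gives $\lambda'\ge a(k-n/2)$, and $\lambda'$ can be taken arbitrarily close to $c_k(H_m)$.
\end{proof}

Given $k$, take $m>ak$.
Lemmas \ref{lem_upper} and \ref{lem_lower} show that
\[
a(k-n/2)\le c_k(H_m)\le n+k.
\]
Dividing by $k$ and letting $k\to\infty$, we get $a\le1$.
This proves Proposition \ref{prop_tori}, and with it Theorem \ref{thm_tori}.
\qed

\end{document}
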